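\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dL}{\partial_\Lambda}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1:}}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\allowdisplaybreaks

\title{The quasi-geostrophic limit of the Boltzmann equation for rotating stratified gases}
\author{Claude}
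\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the three-dimensional viscous quasi-geostrophic equations from the Boltzmann equation for hard spheres. The gas lies above a reflecting ground, under gravity and the full Coriolis force, and its background density decays to vacuum with height. When the Knudsen, Mach, Froude and Rossby numbers vanish at the same rate, every limit point of the fluctuations of renormalized solutions is a global weak solution of the quasi-geostrophic equations. The initial fluctuations may be large and ill-prepared. For well-prepared data, the convergence is strong as long as the limit is regular.
\end{abstract}
{\par\noindent\bf Keywords:} Boltzmann equation; hydrodynamic limit; quasi-geostrophic equations; renormalized solutions; stratified flows

\section{Introduction}

The Boltzmann equation in a rotating frame and under gravity,
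\begin{equation}\label{boltz}
\begin{cases}
\eps\partial_tF+v\cdot\nabla_xF-(e_3+\Lambda\times v)\cdot\nabla_vF=\eps^{-1}\mathcal B(F) & \text{in }\Omega\times\R^3,\\
F(t,x,v_h,v_3)=F(t,x,v_h,-v_3) & \text{on }\{z=0\},
\end{cases}
\end{equation}
is the molecular description of an atmosphere above a flat, specularly reflecting ground. The unknown $F(t,x,v)\ge0$ is the density of molecules with position $x=(x_h,z)\in\Omega:=\mathbb T^2\times(0,\infty)$ and velocity $v=(v_h,v_3)$, and $\mathcal B$ is the hard-sphere collision integral. Lengths are measured in scale heights, and velocities in thermal speeds. The constant vector $\Lambda=(\Lambda_h,\lambda)$ is twice the angular velocity of the frame; as usual, the centrifugal force is absorbed in the gravity. We assume that $\lambda\ne0$, which only excludes the equator. System \eqref{boltz} admits the isothermal resting state $\rho M$, where
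\[
\rho(z):=e^{-z},\qquad M(v):=(2\pi)^{-3/2}e^{-|v|^2/2}.
\]
For fluctuations of size $\eps$ about this state, the Knudsen, Mach, Froude and Rossby numbers are all of order $\eps$. The classical prediction for a rapidly rotating, strongly stratified atmosphere is that the slow motion is quasi-geostrophic (see \cite{Charney,Pedlosky}).

The derivation of fluid equations from kinetic theory is a part of Hilbert's sixth problem. Bardos, Golse and Levermore \cite{BGL1,BGL2} proposed to carry it out for the renormalized solutions of DiPerna and Lions \cite{DPL89,DPL91}. After \cite{LM01,GL}, the incompressible Navier--Stokes limit was proved by Golse and Saint-Raymond \cite{GSR04,GSR09}. It was extended to other collision kernels, to bounded domains and to plasmas in \cite{LeMa,JM,ASR}, and the Boussinesq regime was studied in \cite{EML,AEMN}. In these works the reference Maxwellian is uniform in space, and gravity, when present, has size $O(\eps)$. Potentials of order one have been treated at fixed Knudsen number (see, e.g., \cite{Kim,KL}). On the other hand, the rigorous derivations of quasi-geostrophic and anelastic models start from fluid equations (see, e.g., \cite{BB,EM,DG,Charve,DFSW} and \cite{Masmoudi,FN,OW}). We know of no derivation of a geostrophic model from the Boltzmann equation, even for smooth solutions or for a short time.

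Our purpose is to give such a derivation, globally in time and for arbitrary initial fluctuations of bounded entropy. Let $\dL:=\lambda^{-1}\Lambda\cdot\nabla$ and $\nabla_h^\perp:=(-\partial_2,\partial_1)$. The limit is determined by the relative pressure fluctuation $p(t,x)$, through the balance relations
\begin{equation}\label{balance}
\begin{gathered}
u[p]:=(\lambda^{-1}\nabla_h^\perp p,0),\qquad \theta[p]:=\dL p,\\
\cG[p]:=p-\theta[p]+u[p]\cdot v+\tfrac12(|v|^2-3)\,\theta[p].
\end{gathered}
\end{equation}
With $u=u[p]$ and $\theta=\theta[p]$, the pressure solves the quasi-geostrophic system
\begin{equation}\label{QG}
\begin{cases}
\rho(\partial_t+u\cdot\nabla)Q=\mu\lambda^{-2}\Delta\Delta_hp+\kappa\Delta\dL^2p & \text{in }\Omega,\\
(\partial_t+u\cdot\nabla)s=\mu\lambda^{-2}\partial_z\Delta_hp+\kappa\Delta\theta,\quad \partial_z\theta=0 & \text{on }\{z=0\},\\
Q=\lambda^{-2}\Delta_hp+\frac52\rho^{-1}\dL(\rho\,\dL p),\quad s=\frac52\theta-p.
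\end{cases}
\end{equation}
The constants $\mu,\kappa>0$ are the viscosity and the heat conductivity of the gas, given in \eqref{mukappa}.

\begin{remark}
When $\Lambda$ is vertical, $\lambda Q$ is Charney's potential vorticity for the density $e^{-z}$ and the squared buoyancy frequency $2/5$. The term $-p$ in the surface entropy $s$ is the correction of White \cite{White}. For a tilted axis, compare \cite{LMR}. The aspect ratio and the Reynolds number are of order one in our scaling, so the dissipation in \eqref{QG} is molecular.
\end{remark}

Two features distinguish this problem from the incompressible limit. First, both forces belong to the singular operator. This operator carries acoustic and inertia-gravity waves, whose amplitude is of order one for ill-prepared data. We must show that they exert no net force on the slow motion, either in the interior or on the ground, where $s$ is an additional dynamical unknown. That conservation of potential vorticity should prevent such forcing is known from the Boussinesq equations (see \cite{EM}). We prove it here by a local identity, the quadratic part of Ertel's theorem, in the manner of the compensated compactness arguments of \cite{LM99,GaSR}. Second, the gas is nearly collisionless at high altitude, and the entropy dissipation carries the degenerate weight $\rho^2$. We therefore pass to the limit below each finite height. A Hardy inequality then shows that no condition at infinity is needed.

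The kinetic part of the proof follows the scheme of \cite{GSR09}: square-root fluctuations, a relaxation estimate, and the dispersion argument of \cite{GSR02}. The conservation defects are handled by the collision symmetries, as in \cite{GL,GSR09}. We prove all of these steps in the presence of the forces and the ground. They are shortened by an $L^3$ estimate in the velocity variable, and by following only those trajectories which move away from the ground.

We now state the results. The entropy $H$, the Hilbert space $\cH$, the dissipation form $\fa$ and the notions of solution are defined in section \ref{sec:prelim}.

\begin{thm}\label{thm:weak}
Let $F_\eps$, $\eps\to0$, be renormalized solutions to \eqref{boltz} whose initial data satisfy $H(F^{in}_\eps)\le H_0\eps^2$ for some constant $H_0$. Along a subsequence, and for all $T<\infty$,
\begin{align*}
\eps^{-1}(F^{in}_\eps-\rho M)&\rightharpoonup\rho M g^{in} &&\text{weakly in }L^1(\Omega\times\R^3),\\
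\eps^{-1}(F_\eps-\rho M)&\rightharpoonup\rho M\,\cG[p] &&\text{weakly in }L^1((0,T)\times\Omega\times\R^3),
\end{align*}
with $g^{in}\in L^2(\rho M\,dx\,dv)$. Every limit point is of this form, and $p$ is a global weak solution to \eqref{QG}. Its initial value $p^{in}\in\cH$ is determined by
\begin{equation}\label{initial}
(p^{in},\psi)_\cH=\iint g^{in}\,\cG[\psi]\,\rho M\,dx\,dv\qquad\text{for all }\psi\in\cH.
\end{equation}
Moreover, along the subsequence and for all $t\ge0$,
\begin{equation}\label{energy}
\frac12\|p(t)\|_\cH^2+\int_0^t\fa(p,p)\,dt'\le\liminf_{\eps\to0}\eps^{-2}H(F^{in}_\eps).
\end{equation}
\end{thm}

The second theorem concerns data which carry no waves.

\begin{thm}\label{thm:strong}
Let $p^{in}$ and $\nabla_hp^{in}$ belong to $\cH$.
\begin{enumerate}
\item For some $T^*\in(0,\infty]$, there is a weak solution $p$ to \eqref{QG} on $[0,T^*)$, with initial value $p^{in}$, such that $\nabla_hp\in L^\infty(0,T;\cH)$ for all $T<T^*$. One can take $T^*=\infty$ if $\|\nabla_hp^{in}\|_\cH$ is small enough.
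\item Let $(p,T^*)$ be any such solution, and let $F_\eps$ be as in Theorem \ref{thm:weak}, with $g^{in}=\cG[p^{in}]$ for the whole family and $\eps^{-2}H(F_\eps^{in})\to\frac12\|p^{in}\|_\cH^2$. Then, for the whole family and all $T<T^*$,
\begin{align*}
\eps^{-1}(F_\eps-\rho M)&\to\rho M\,\cG[p] &&\text{in }L^2(0,T;L^1(\Omega\times\R^3)),\\
\eps^{-2}H(F_\eps(t))&\to\tfrac12\|p(t)\|_\cH^2 &&\text{in }L^1(0,T).
\end{align*}
\end{enumerate}
\end{thm}

For example, one may take $F^{in}_\eps=\rho M(1+\eps g^{in}_\eps)$ in the second part, where $g^{in}_\eps$ is $\cG[p^{in}]$ truncated at the levels $\pm\eps^{-1/2}$.

\begin{remark}
The theorems apply to every family of renormalized solutions, however it is obtained. The construction of such solutions at fixed $\eps$ belongs to the DiPerna--Lions theory, which was extended to specular walls in \cite{Hamdache} and to force fields in \cite{Lions}. We have not found it written out for the exact combination in \eqref{boltz}, and we neither prove nor use it here. As in \cite{GSR09}, uniqueness of the limit is not asserted for general data.
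\end{remark}

Section \ref{sec:prelim} contains the notation, the definitions and a Hardy-type inequality. The compactness estimates are proved in section \ref{sec:compact}, and the approximate conservation laws in section \ref{sec:laws}. Theorem \ref{thm:weak} is proved in section \ref{sec:limit}, and Theorem \ref{thm:strong} in section \ref{sec:strong}.

\section{Preliminaries}\label{sec:prelim}

We write $y^\perp=(-y_2,y_1)$ for $y\in\R^2$, and
\[
D:=\eps\partial_t,\qquad \cT:=v\cdot\nabla_x-(e_3+\Lambda\times v)\cdot\nabla_v.
\]
The operator $\cT$ is formally skew-adjoint for the measure $\rho M\,dx\,dv$. A \emph{cylinder} is a set $\cC=(0,T)\times\mathbb T^2\times(0,Z)$ with $T,Z<\infty$. Bounds and limits in $L^r_\loc$ are understood on every cylinder, hence up to $t=0$ and $z=0$. Constants may depend on $\Lambda$, $H_0$ and the cylinder, but not on $\eps$.

The collision integral is $\mathcal B(F)=\iint(F'F'_*-FF_*)\,b\,dv_*d\sigma$. Here $\sigma\in\mathbb S^2$, $b=|(v-v_*)\cdot\sigma|$, and the decorations denote evaluation at $v_*$, at $v'=v-((v-v_*)\cdot\sigma)\sigma$ and at $v'_*=v+v_*-v'$. Let $\|\cdot\|_r$ be the norm of $L^r(M\,dv)$, and set
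\[
\la y\ra:=\int yM\,dv,\quad \lla y\rra:=\iiint y\,bMM_*\,dv\,dv_*d\sigma,\quad [y]:=y'+y'_*-y-y_*.
\]
Both $b$ and $MM_*\,dv\,dv_*d\sigma$ are invariant under the two symmetries $(v,v_*)\mapsto(v_*,v)$ and $(v,v_*)\mapsto(v',v'_*)$. If $q$ is even under the first and odd under the second, then, for $y=y(v)$,
\begin{equation}\label{sym}
\lla yq\rra=-\tfrac14\lla[y]q\rra.
\end{equation}

We quote the following classical facts on $\mathcal Ly:=-\iint[y]\,bM_*\,dv_*d\sigma$ (see \cite[Chapter 7]{CIP}). This operator is self-adjoint and nonnegative in $L^2(M\,dv)$. It is a compact perturbation of the multiplication by a function comparable to $1+|v|$. Its kernel is spanned by the components of
\[
\xi:=\bigl(1,\ v,\ \tfrac12(|v|^2-3)\bigr).
\]
Let $\Pi$ be the orthogonal projection onto the kernel, and $\Pi^\perp:=I-\Pi$. Then each $Y$ with $\Pi Y=0$ has a unique preimage $\hat Y$ with $\Pi\hat Y=0$, and
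\begin{equation}\label{inverse}
\mathcal L\hat Y=Y,\qquad \|(1+|v|)\hat Y\|_2\le C\|Y\|_2.
\end{equation}
This applies to $A:=v\otimes v-\frac13|v|^2I$ and $B:=\frac12(|v|^2-5)v$. By isotropy, there are $\mu,\kappa>0$ such that
\begin{equation}\label{mukappa}
\la\hat A_{ij}A_{kl}\ra=\mu(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}),\qquad \la\hat B_iB_j\ra=\kappa\delta_{ij},
\end{equation}
and $\la\hat A_{ij}B_k\ra=\la\hat B_kA_{ij}\ra=0$.

For $U=(n,u,\theta)$ with $u=(u_h,w)$, we always write $p=n+\theta$ and $s=\frac32\theta-n$. A direct calculation gives
\begin{equation}\label{TU}
\begin{gathered}
\cT(\xi\cdot U)=A:\nabla u+B\cdot\nabla\theta+\xi\cdot\mathcal AU,\\
\mathcal AU:=\bigl(\dv u-w,\ \Lambda\times u+\nabla p-\theta e_3,\ \tfrac23\dv u\bigr).
\end{gathered}
\end{equation}
Since $\lambda\ne0$, the equation $\mathcal AU=0$ holds if and only if $\xi\cdot U=\cG[p]$.

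For $F=\rho MG$, let $H(F):=\int_\Omega\rho\la\mathfrak h(G)\ra\,dx$, where $\mathfrak h(G):=G\log G-G+1$.

\begin{definition}[Renormalized solutions]\label{def:ren}
A measurable function $F=\rho MG\ge0$ is a renormalized solution to \eqref{boltz}, with initial value $F^{in}=\rho MG^{in}$ of finite entropy, if the following two conditions hold. First, for almost every $t>0$,
\begin{equation}\label{entropy}
H(F(t))+\frac1{4\eps^2}\int_0^t\!\!\int_\Omega\rho^2\lla(G'G'_*-GG_*)\log\tfrac{G'G'_*}{GG_*}\rra\le H(F^{in}).
\end{equation}
Second,
\begin{equation}\label{ren}
\begin{aligned}
&\int_0^\infty\!\!\int_\Omega\rho\la\Gamma(G)(D+\cT)\varphi\ra+\eps\int_\Omega\rho\la\Gamma(G^{in})\varphi|_{t=0}\ra\\
&\qquad+\frac1\eps\int_0^\infty\!\!\int_\Omega\rho^2\lla\varphi\,\Gamma'(G)(G'G'_*-GG_*)\rra=0
\end{aligned}
\end{equation}
for every $\Gamma\in C^1([0,\infty))$ whose derivative has compact support, and every $\varphi\in C^1_c([0,\infty)\times\overline\Omega\times\R^3)$ which is even in $v_3$ on $\{z=0\}$.
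\end{definition}

No local conservation of momentum or energy is assumed. For the limit system, let
\[
\cH:=\{p:\ p,\nabla p\in L^2(\rho\,dx)\},\qquad \cV:=\{p\in\cH:\ \nabla^2p\in L^2(\Omega)\}.
\]
With $X[p]:=(\lambda^{-1}\nabla_h^\perp p,\sqrt{5/2}\,\dL p)$, we define
\begin{align*}
(p,\psi)_\cH&:=\int_\Omega\rho\la\cG[p]\cG[\psi]\ra=\int_\Omega\rho\,X[p]\cdot X[\psi]+\int_{z=0}p\psi,\\
\fa(p,\psi)&:=\int_\Omega\bigl(\mu\nabla u[p]:\nabla u[\psi]+\kappa\nabla\theta[p]\cdot\nabla\theta[\psi]\bigr),\\
\fb(p_1,p_2,p_3)&:=\int_\Omega\rho\,X[p_2]\cdot(u[p_1]\cdot\nabla)X[p_3].
\end{align*}
The two expressions for $(p,\psi)_\cH$ agree by an integration by parts. The norm of $\cH$ is equivalent to that of $H^1(\rho\,dx)$, and $\fa(p,p)$ is comparable to $\|\nabla^2p\|^2_{L^2(\Omega)}$. We put $\|p\|_\cV^2:=\|p\|_\cH^2+\fa(p,p)$.

\begin{definition}[Weak solutions]\label{def:weak}
A weakly continuous $p:[0,T^*)\to\cH$ is a weak solution to \eqref{QG} with initial value $p^{in}$ if $p\in L^2(0,T;\cV)$ for all $T<T^*$ and, for all $\psi\in C_c^\infty([0,T^*)\times\overline\Omega)$,
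\begin{equation}\label{weakQG}
\int_0^{T^*}\bigl((p,\partial_t\psi)_\cH+\fb(p,p,\psi)-\fa(p,\psi)\bigr)\,dt+(p^{in},\psi(0))_\cH=0.
\end{equation}
\end{definition}

For smooth $p$, one has
\[
(p,\psi)_\cH=-\int_\Omega\rho Q\psi-\int_{z=0}s\psi,\qquad
\fb(p,p,\psi)=-\int_\Omega\rho Q\,u\cdot\nabla\psi-\int_{z=0}s\,u\cdot\nabla\psi.
\]
After integrating by parts in $\fa$, one sees that \eqref{weakQG} encodes all three equations in \eqref{QG}.

The energy is weighted by the vanishing density, while the dissipation is not. The same occurs in the anelastic equations with vacuum, which Liu and Titi \cite{LT} treat by Hardy inequalities with a shifted weight. We use such an inequality on the half-line.

\begin{lm}[Hardy-type inequality]\label{lm:hardy}
For $p\in\cV$,
\begin{equation}\label{hardy}
\int_\Omega\Bigl(\frac{|\nabla p|^2}{(1+z)^2}+\frac{p^2}{(1+z)^4}\Bigr)\le C\|p\|_\cV^2,\qquad \|\nabla_hp\|_\cH^2\le C\fa(p,p).
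\end{equation}
The space $C_c^\infty(\overline\Omega)$ is dense in $\cV$, and $\cV$ is compactly embedded in $\cH$. The form $\fb$ is antisymmetric in its last two arguments, and
\begin{equation}\label{trilinear}
|\fb(p_1,p_2,p_3)|\le C\|\nabla_hp_3\|_\cH\prod_{i=1,2}\|p_i\|_\cH^{1/4}\|p_i\|_\cV^{3/4}.
\end{equation}
\end{lm}

\begin{proof}
For $k<-1$ and $y=y(z)$, integration by parts gives
\[
|k+1|\int_0^R(1+z)^ky^2\le y(0)^2+2\int_0^R(1+z)^{k+1}|y\,\partial_zy|.
\]
Hence $\int_0^\infty(1+z)^ky^2\le Cy(0)^2+C\int_0^\infty(1+z)^{k+2}|\partial_zy|^2$. Apply this to $\nabla p$ with $k=-2$, then to $p$ with $k=-4$, and use the trace theorem. This proves the first inequality in \eqref{hardy}. The second is the Poincar\'e inequality on $\mathbb T^2$.

Cutting $p$ off between the heights $R$ and $2R$ produces in $\nabla^2p$ terms bounded by $C|\nabla p|/R+C|p|/R^2$. They tend to zero in $L^2$ by \eqref{hardy}, and the density follows by mollification. Also by \eqref{hardy}, the tails of the $\cH$-norm are uniformly small on bounded subsets of $\cV$. Thus Rellich's theorem gives the compactness.

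Finally, \eqref{hardy} and the Sobolev inequality give $\|\rho^{1/6}X[p]\|_{L^6}\le C\|p\|_\cV$. Since $\int\rho|X|^4\le\|\rho^{1/2}X\|_{L^2}\|\rho^{1/6}X\|_{L^6}^3$, H\"older's inequality yields \eqref{trilinear}. The antisymmetry holds for test functions, because $u[p_1]$ is horizontal and divergence free. It extends to $\cV$ by density.
\end{proof}

\section{Uniform estimates and compactness}\label{sec:compact}

In sections \ref{sec:compact}--\ref{sec:limit}, the hypotheses of Theorem \ref{thm:weak} are in force and $\eps\le1$. The index $\eps$ is often omitted. Set
\begin{gather*}
g:=\frac2\eps(\sqrt G-1),\qquad q:=\frac1{\eps^2}\bigl(\sqrt{G'G'_*}-\sqrt{GG_*}\bigr),\\
a:=\|g\|_2,\qquad d:=\lla q^2\rra^{1/2},\qquad m:=\eps^{-2}\la\mathfrak h(G)\ra.
\end{gather*}
Recall that $\mathfrak h(G)\ge(\sqrt G-1)^2$ and $(y_1-y_2)\log(y_1/y_2)\ge4(\sqrt{y_1}-\sqrt{y_2})^2$. Hence $a^2\le4m$, and \eqref{entropy} gives
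\begin{equation}\label{bounds}
\int_\Omega\rho\,m(t)+\int_0^t\!\!\int_\Omega\rho^2d^2\le\eps^{-2}H(F^{in}_\eps)\le H_0.
\end{equation}
On each cylinder, therefore, $a^2$ and $m$ are bounded in $L^\infty_tL^1_x$, and $d$ is bounded in $L^2_{t,x}$.

\begin{lm}\label{lm:velocity}
Let $\tilde g:=\min\{|g|,2\eps^{-1}e^{|v|^2/16}\}$. For $\Pi Y=0$, let $\mathcal Q_Y(g):=\lla\hat Y(g'g'_*-gg_*)\rra$. Then, for almost every $(t,x)$,
\begin{gather}
\eps^{-1}\la Yg\ra=\tfrac12\mathcal Q_Y(g)-2\lla\hat Yq\rra,\label{moment}\\
\|\Pi^\perp g\|_2\le C\eps(a^2+d),\label{relax}\\
\|\tilde g\|_3^2\le C(a^2+d),\qquad \|(1+|v|)g\|_2^2\le C(m+d).\label{L3}
\end{gather}
\end{lm}

\begin{proof}
Substituting $\sqrt G=1+\eps g/2$ in the definition of $q$ gives
\[
[g]=2\eps q-\tfrac\eps2(g'g'_*-gg_*).
\]
By \eqref{inverse} and $b\le(1+|v|)(1+|v_*|)$, the norm of $b\hat Y$ in $L^2(MM_*\,dv\,dv_*d\sigma)$ is at most $C\|Y\|_2$. Thus the integrals in $\la Yg\ra=-\lla[\hat Y]g\rra=-\lla\hat Y[g]\rra$ converge absolutely, and \eqref{moment} follows. For the same reason, $|\lla\hat Yq\rra|\le C\|Y\|_2\,d$, and
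\begin{equation}\label{Qcont}
|\mathcal Q_Y(g_1)-\mathcal Q_Y(g_2)|\le C\|Y\|_2\|g_1-g_2\|_2(\|g_1\|_2+\|g_2\|_2).
\end{equation}
Taking $Y=\Pi^\perp g$ in \eqref{moment} proves \eqref{relax}.

Next, $\tilde g\le|\Pi g|+y$, where $y:=\min\{|\Pi^\perp g|,\tilde g\}$. We have $\|\Pi g\|_3\le Ca$. Since $e^{|v|^2/16}\in L^6(M\,dv)$, we also have $\|y\|_6\le C/\eps$. Therefore
\[
\|y\|_3^2\le\|y\|_2\|y\|_6\le C(a^2+d),
\]
which is the first bound in \eqref{L3}. Where $|g|>\tilde g$, one has $G>4$ and $|v|^2<8\log G$. There, $\eps^2(1+|v|)^2g^2\le CG\log G\le C\mathfrak h(G)$. The rest of $(1+|v|)g$ is controlled by $\|\tilde g\|_3$.
\end{proof}

For $N\ge2$, fix a smooth nondecreasing $\Gamma_N$, equal to $G-1$ for $G\le N$ and constant for $G\ge N+1$. Put
\[
f:=\frac{\Gamma_N(G)}\eps,\qquad r_1:=\frac{\Gamma_N'(G)\sqrt G-1}\eps,\qquad r:=r_1+\tfrac12(1+\eps r_1)g_*.
\]
Then $\Gamma_N'(G)\sqrt{GG_*}=1+\eps r$, and
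\begin{equation}\label{fr}
|f|+|r_1|\le C_N\min\{|g|,\eps^{-1}\}\le C_N\tilde g,\qquad |g|\le2|f|\ \text{ where }G\le N.
\end{equation}
Note that $G'G'_*-GG_*=2\eps^2q\sqrt{GG_*}+\eps^4q^2$. Using \eqref{ren} with $\Gamma_N$ and with $\Gamma_N^2$, we get
\begin{equation}\label{eqf}
\begin{gathered}
(D+\cT)f=S,\qquad (D+\cT)f^2=2fS,\\
S:=\rho\iint\bigl(2q+2\eps qr+\eps^2\Gamma_N'(G)q^2\bigr)bM_*\,dv_*d\sigma.
\end{gathered}
\end{equation}
By \eqref{L3} and \eqref{fr}, $\lla f^2+r^2\rra\le C_N(m+d)$. Hence
\begin{equation}\label{Sbound}
\Bigl\la|S|+|fS|+\eps^{-1}\Bigl|S-2\rho\iint q\,bM_*\,dv_*d\sigma\Bigr|\Bigr\ra\le C_N(m+d+d^2),
\end{equation}
and the right-hand side is bounded in $L^1_\loc$.

Let $(\mathsf x(\tau),\mathsf v(\tau))$ be the characteristic of $\cT$ issued from $(x,v)$, ignoring the ground. This flow is affine and preserves the Lebesgue measure, and
\[
\mathsf x(\tau)=x+\mathsf M(\tau)v+\mathsf c(\tau),\qquad \mathsf M(\tau)=\tau I+O(\tau^2).
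\]
For $R\ge2$, let $K_R^\pm:=\{|v|\le R,\ \pm v_3\ge1/R\}$. There is $\tau_R>0$ such that, for $v\in K_R^\pm$ and $0\le\pm\tau\le\tau_R$, the characteristic has speed at most $2R$ and stays above its starting height. In particular it does not meet the ground. Integrating \eqref{eqf} along it and using \eqref{Sbound}, we obtain, for $y=f$ and for $y=f^2$,
\begin{equation}\label{duhamel}
\int_{\cC\cap\{t>-\tau\}}\int_{K_R^\pm}\bigl|y(t+\eps\tau,\mathsf x(\tau),\mathsf v(\tau))-y(t,x,v)\bigr|\,dv\,dx\,dt\le C_{N,R}|\tau|.
\end{equation}

\begin{lm}\label{lm:ui}
The family $a_\eps^2$ is uniformly integrable on each cylinder.
\end{lm}

\begin{proof}
Let $E\subset\cC$ be measurable, with time slices $E_t$. Where $G>N$, one has $\eps^2g^2\le4G\le C\mathfrak h(G)/\log N$. Let $\omega_R$ be the $M\,dv$-measure of the complement of $K_R^+\cup K_R^-$, so that $\omega_R\to0$ as $R\to\infty$. By \eqref{L3}, \eqref{fr} and H\"older's inequality,
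\begin{equation}\label{uisplit}
\int_Ea^2\le\frac C{\log N}+C_N\omega_R^{1/3}+C\sum_\pm\int_E\int_{K_R^\pm}f^2\,dv.
\end{equation}
Take $\tau$ small, with the sign $\pm$. The times $t<|\tau|$ contribute at most $C_{N,R}|\tau|$ to the last integral. For the other times we use \eqref{duhamel} and change variables along the flow. With a larger cylinder $\cC'$, this gives
\[
\int_E\int_{K_R^\pm}f^2\le C_{N,R}|\tau|+\int_{\cC'}\int_{|v|\le2R}\mathbf 1_E(t-\eps\tau,\mathsf x(-\tau))f^2(t,x,v)\,dv\,dx\,dt.
\]
For fixed $(t,x)$, the indicator restricts $v$ to a set of measure at most $C|\tau|^{-3}|E_{t-\eps\tau}|$. By H\"older's inequality, \eqref{L3} and \eqref{bounds}, the last term is at most
\[
\frac{C_{N,R}}{|\tau|}\int_{\cC'}|E_{t-\eps\tau}|^{1/3}(a^2+d)\,dx\,dt\le\frac{C_{N,R}}{|\tau|}|E|^{1/3}.
\]
With $|\tau|=|E|^{1/6}$, the sum in \eqref{uisplit} is at most $C_{N,R}|E|^{1/6}$ for small $|E|$. It remains to choose first $N$ large, then $R$ large, and then $|E|$ small.
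\end{proof}

From now on $N=2$. Let $\gamma(y):=|y|\min\{1,\eps|y|\}$, a $2$-Lipschitz function. Where $G\le2$, we have $f=g+\eps g^2/4$ and $r_1=g/2$. Where $G>2$, we have $|g|\le C\gamma(g)$. Thus
\begin{equation}\label{gamma}
|f-g|+|r_1-\tfrac12g|\le C\gamma(g)\le C|\Pi^\perp g|+C\gamma(\Pi g).
\end{equation}
By Lemma \ref{lm:ui}, $a^2\min\{1,\eps a\}\to0$ in $L^1_\loc$. By \eqref{relax} and $\|\Pi^\perp g\|_2\le a$,
\[
\|\Pi^\perp g\|_2^2+\|\gamma(\Pi g)\|_2^2\le Ca^2\min\{1,\eps a\}+C\eps^2d^2.
\]
Combining this with \eqref{gamma}, and interpolating with the second bound in \eqref{L3}, we conclude that
\begin{equation}\label{strongrelax}
\|(1+|v|)^{1/2}\Pi^\perp g\|_2+\|\gamma(g)\|_2+\|f-\Pi g\|_2+\|r_1-\tfrac12\Pi g\|_2\to0\quad\text{in }L^2_\loc.
\end{equation}

Define the fluid variables $U_\eps=(n_\eps,u_\eps,\theta_\eps)$ by $\Pi g_\eps=\xi\cdot U_\eps$. They are equicontinuous in space and in the fast time, in the following sense.

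\begin{lm}\label{lm:trans}
On each cylinder,
\[
\lim_{\delta\to0}\ \limsup_{\eps\to0}\ \sup_{(\tau,y)\in[0,\delta]^4}\|U_\eps(\cdot+\eps\tau,\cdot+y)-U_\eps\|_{L^2(\cC)}=0.
\]
\end{lm}

\begin{proof}
By Lemma \ref{lm:ui}, it suffices to prove the statement with $L^1$ in place of $L^2$. Choose a smooth $\zeta:\R^3\to\R^5$, supported in the interior of $K_2^+$, with $\int\zeta\otimes\xi\,dv=I$. Then $U_\eps=\int\zeta\,\Pi g\,dv$. By \eqref{duhamel}, \eqref{strongrelax} and $\mathsf v(\tau)=v+O(\tau)$, we have in $L^1_\loc$, uniformly for small $\tau>0$,
\[
U_\eps(t,x)=\int\zeta(v)\,\xi(v)\cdot U_\eps(t+\eps\tau,\mathsf x(\tau))\,dv+O(\tau)+o(1).
\]
Average this over $\tau\in(\tau_0,2\tau_0)$ with a smooth, compactly supported weight, and substitute $y=\mathsf M(\tau)v+\mathsf c(\tau)$. The result is
\[
U_\eps(t,x)=\iint k(\tau,y)\,U_\eps(t+\eps\tau,x+y)\,d\tau\,dy+O(\tau_0)+o(1),
\]
where $k$ is a smooth matrix kernel, independent of $\eps$, with compact support in $\{\tau>0,\ y_3>0\}$. The derivatives $D$ and $\nabla$ of the integral are bounded by $C(\tau_0)$ in $L^1_\loc$. The $L^1$ modulus in question is thus at most $C\tau_0+C(\tau_0)\delta$. Let $\delta\to0$ and then $\tau_0\to0$.
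\end{proof}

\section{The approximate conservation laws}\label{sec:laws}

Let $\chi_\eps(v):=\chi(\eps^{1/4}|v|)$, where $\chi$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By the Gaussian decay of $M$, all polynomial moments of $1-\chi_\eps$ and $|\nabla\chi_\eps|$ are smaller than any power of $\eps$.

\begin{lm}\label{lm:laws}
The following limits hold in $L^1_\loc$:
\begin{gather}
\eps^{-1}\la\xi\chi_\eps S\ra\to0,\label{defect}\\
\begin{gathered}
\eps^{-1}\la Af\ra-u_\eps\otimes u_\eps+\tfrac13|u_\eps|^2I+2\lla\hat Aq\rra\to0,\\
\eps^{-1}\la Bf\ra-\tfrac52\theta_\eps u_\eps+2\lla\hat Bq\rra\to0.
\end{gathered}\label{flux}
\end{gather}
\end{lm}

\begin{proof}\leavevmode
\step1 the conservation defects. For each component $\xi_j$ of $\xi$,
\[
\eps^{-1}\la\xi_j\chi_\eps S\ra=\rho\lla\xi_j\chi_\eps(2\eps^{-1}q+2qr+\eps\Gamma_2'(G)q^2)\rra.
\]
The last term is at most $C\eps^{1/2}d^2$. The function $r_0:=\frac12(\Pi g+(\Pi g)_*)$ is invariant under both collision symmetries. Applying \eqref{sym} to $q$ and to $qr_0$, we find
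\[
\lla\xi_jq\rra=\lla\xi_jqr_0\rra=0.
\]
Inserting $\chi_\eps$ changes these two integrals by at most $C\eps^2d(1+a)$. Since $d$ is bounded in $L^2_\loc$, it remains to show that $\lla\xi_j^2(r-r_0)^2\rra\to0$ in $L^1_\loc$. Write
\[
r-r_0=(r_1-\tfrac12\Pi g)+\tfrac12(1+\eps r_1)(\Pi^\perp g)_*+\tfrac\eps2r_1(\Pi g)_*.
\]
By \eqref{fr}, the three contributions are bounded, respectively, by constant multiples of
\[
\|r_1-\tfrac12\Pi g\|_2\,\|r_1-\tfrac12\Pi g\|_3,\qquad \|(1+|v|)^{1/2}\Pi^\perp g\|_2^2,\qquad a^2\min\{1,\eps a\}.
\]
They tend to zero by \eqref{L3}, \eqref{strongrelax} and Lemma \ref{lm:ui}.

\step2 the fluxes. Let $Y$ be a component of $A$ or $B$. We claim that
\[
|\eps^{-1}(f-g)-\tfrac14f^2|\le C|f|\gamma(g).
\]
Where $G\le2$, the left-hand side is $\frac14|f-g||f+g|$, and the claim follows from \eqref{fr} and \eqref{gamma}. Where $G>2$, it follows from $\eps^{-1}\le f\le C|g|\le C\gamma(g)$. Now $\|Yf\|_2\le C\|\tilde g\|_3$ is bounded in $L^2_\loc$. Hence \eqref{strongrelax} gives
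\[
\eps^{-1}\la Y(f-g)\ra=\tfrac14\la Y(\Pi g)^2\ra+o(1)\quad\text{in }L^1_\loc.
\]
Next, $[\Pi g]=0$ implies $(\Pi g)'(\Pi g)'_*-\Pi g\,(\Pi g)_*=-\frac12[(\Pi g)^2]$. Thus $\mathcal Q_Y(\Pi g)=\frac12\la Y(\Pi g)^2\ra$. From \eqref{moment}, \eqref{Qcont} and \eqref{strongrelax}, we arrive at
\[
\eps^{-1}\la Yf\ra=\tfrac12\la Y(\Pi g)^2\ra-2\lla\hat Yq\rra+o(1)\quad\text{in }L^1_\loc.
\]
Evaluating the Gaussian moments yields \eqref{flux}.
\end{proof}

We record two consequences. Let $\Xi\in C_c^\infty((0,\infty)\times\overline\Omega;\R^5)$, with the coefficient of $v_3$ vanishing on the ground. Take $\varphi=\chi_\eps\,\xi\cdot\Xi$ in \eqref{ren}. By \eqref{strongrelax} and \eqref{defect},
\begin{equation}\label{wave}
\int_0^\infty\!\!\int_\Omega\rho\la(\xi\cdot U_\eps)(D+\cT)(\xi\cdot\Xi)\ra=\int_0^\infty\!\!\int_\Omega R_\eps\cdot(\Xi,D\Xi,\nabla\Xi),
\end{equation}
where $R_\eps$ does not depend on $\Xi$ and tends to zero in $L^1_\loc$. In view of \eqref{TU}, this is the wave system $DU_\eps+\mathcal AU_\eps=0$, with $w_\eps=0$ on the ground, up to small errors.

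Next, let $\psi\in C_c^\infty([0,\infty)\times\overline\Omega)$, $\phi:=u[\psi]$ and $\beta:=\theta[\psi]$. The function $\cG[\psi]$ is even in $v_3$, and $\cT\cG[\psi]=A:\nabla\phi+B\cdot\nabla\beta$ by \eqref{TU}. Take $\varphi=\chi_\eps\cG[\psi]$ in \eqref{ren}, and use Lemma \ref{lm:laws} and $\dv\phi=0$. With $f^{in}:=\Gamma_2(G^{in})/\eps$, this gives
\begin{equation}\label{slow}
\begin{aligned}
&\int_0^\infty\!\!\int_\Omega\rho\la f\cG[\partial_t\psi]\ra+\int_\Omega\rho\la f^{in}\cG[\psi(0)]\ra+\cN(U_\eps)\\
&\qquad-2\int_0^\infty\!\!\int_\Omega\rho\bigl(\lla\hat Aq\rra:\nabla\phi+\lla\hat Bq\rra\cdot\nabla\beta\bigr)\to0,
\end{aligned}
\end{equation}
where
\[
\cN(U):=\int_0^\infty\!\!\int_\Omega\rho\bigl(u\otimes u:\nabla\phi+\tfrac52\theta\,u\cdot\nabla\beta\bigr).
\]
If instead $\psi\in C_c^\infty(\overline\Omega)$ is independent of time, the same computation shows that
\begin{equation}\label{W11}
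t\mapsto\int_\Omega\rho\la f\chi_\eps\cG[\psi]\ra\,dx\quad\text{is bounded in }W^{1,1}(0,T).
\end{equation}

\section{The limit for general initial data}\label{sec:limit}

This section proves Theorem \ref{thm:weak} in five steps: identifying the balance relations; deriving the energy inequality; regularizing the waves; computing their mean effect; and passing to the limit.

\step1 the balance relations. By \eqref{bounds}, along a subsequence of any given sequence, $g_\eps\rightharpoonup\bar g$ weakly-$*$ in $L^\infty(0,\infty;L^2(\rho M))$, and $\rho q_\eps\rightharpoonup\rho\bar q$ weakly in $L^2$. Likewise, $2\eps^{-1}(\sqrt{G^{in}}-1)\rightharpoonup g^{in}$ in $L^2(\rho M)$. The measure $\rho M\,dx\,dv$ is finite, and
\[
|\eps^{-1}(G-1)-g|+|f-g|\le C\eps g^2,
\]
also at the initial time. This gives the weak $L^1$ convergences in the theorem, with $\bar g$ in place of $\cG[p]$. It also shows that $f\rightharpoonup\bar g$ and $f^{in}\rightharpoonup g^{in}$ in the corresponding $L^2$ spaces.

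By \eqref{strongrelax}, $\bar g=\xi\cdot U$, where $U=(n,u,\theta)$ is the weak limit of $U_\eps$. Passing to the limit in \eqref{eqf} with \eqref{Sbound}, we get, in the sense of distributions,
\[
A:\nabla u+B\cdot\nabla\theta+\xi\cdot\mathcal AU=2\rho\iint\bar q\,bM_*\,dv_*d\sigma.
\]
The function $\bar q$ has the symmetries of $q$. Taking the moments against $\xi$ gives $\mathcal AU=0$, by \eqref{sym}. Thus $w=0$ and $\bar g=\cG[p]$, with $p\in L^\infty(0,\infty;\cH)$. With $\Sigma:=\nabla u+\nabla u^\top$, the moments against $\hat A$ and $\hat B$ give
\begin{equation}\label{constitutive}
2\rho\lla\hat A\bar q\rra=\mu\Sigma,\qquad 2\rho\lla\hat B\bar q\rra=\kappa\nabla\theta.
\end{equation}
Hence $\Sigma$ and $\nabla\theta$ belong to $L^2((0,\infty)\times\Omega)$, with no weight. As $u$ is horizontal and divergence free, Fourier series in $x_h$ show that $\frac12\int_\Omega|\Sigma|^2=\int_\Omega|\nabla u|^2$. Therefore $p\in L^2(0,T;\cV)$ for all $T$.

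\step2 the energy inequality. We argue as in \cite{BGL2}. For fixed $(t,x)$, let $y:=\frac12\hat A:\Sigma+\hat B\cdot\nabla\theta$ and $\mathcal D:=\frac\mu2|\Sigma|^2+\kappa|\nabla\theta|^2$. By \eqref{mukappa}, \eqref{constitutive} and \eqref{sym},
\[
\mathcal D=\la y\mathcal Ly\ra=\tfrac14\lla[y]^2\rra,\qquad \mathcal D=2\rho\lla y\bar q\rra=-\tfrac\rho2\lla[y]\bar q\rra.
\]
The Cauchy--Schwarz inequality gives $\mathcal D\le\rho^2\lla\bar q^2\rra$, so that
\begin{equation}\label{diss}
\int_0^t\fa(p,p)\le\liminf_{\eps\to0}\int_0^t\!\!\int_\Omega\rho^2d_\eps^2.
\end{equation}
Next, let $k_\eps:=\eps^{-1}\operatorname{sgn}(G-1)\sqrt{2\mathfrak h(G)}$. Then $\la k_\eps^2\ra=2m$, and
\begin{equation}\label{kappr}
|k_\eps-g|+|k_\eps-\eps^{-1}(G-1)|\le C\eps k_\eps^2.
\end{equation}
Indeed, this is Taylor's formula for $G$ near $1$, and elsewhere $\eps|k_\eps|$ is bounded below. Thus $k_\eps\rightharpoonup\cG[p]$ weakly in $L^2(0,T;L^2(\rho M))$. Integrate \eqref{bounds} against a nonnegative function of $t$, and use weak lower semicontinuity. This proves \eqref{energy} for almost every $t$.

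\step3 regularization of the waves. Fix $\psi$ as in \eqref{slow}, and let $V_\eps:=U_\eps-U\rightharpoonup0$. Since $\cN$ is a quadratic form, $\cN(U_\eps)-\cN(U)-\cN(V_\eps)\to0$. Our goal is to show that
\begin{equation}\label{goal}
\cN(V_\eps)\to0.
\end{equation}
Take $0\le\eta\in C_c^\infty(0,1)$ with integral one, and let $\eta_\delta:=\delta^{-1}\eta(\cdot/\delta)$. For $0<\delta'\le\delta\le1$, define
\[
W(t,x):=\iint V_\eps(t+\eps\tau,x+y)\,\eta_\delta(\tau)\eta_\delta(y_1)\eta_\delta(y_2)\eta_{\delta'}(y_3)\,d\tau\,dy.
\]
By Lemma \ref{lm:trans} and the continuity of translations of $U$,
\begin{equation}\label{VW}
\limsup_{\eps\to0}|\cN(V_\eps)-\cN(W)|\le\varpi(\delta),
\end{equation}
where $\varpi(\delta)\to0$ as $\delta\to0$, and $\varpi$ is independent of $\delta'$.

Fix $\delta$ and $\delta'$. The function $W$ is smooth up to $t=0$ and $z=0$. By \eqref{bounds}, $W$ and its derivatives $D^j\nabla^kW$ are bounded in $L^\infty_\loc$. The operator $\mathcal A$ has constant coefficients, and $\mathcal AU=0$. Also, $D$ applied to the regularization of $U$ tends to zero in $L^2_\loc$, together with its spatial derivatives. Hence \eqref{wave} shows that $DW+\mathcal AW$ and its spatial derivatives tend to zero in $L^1_\loc$.

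Until \eqref{goal} is proved, the letters $n,u,w,\theta,p,s$ refer to $W$. Up to the errors just described,
\begin{equation}\label{W}
Dn=w-\dv u,\qquad Du=\theta e_3-\nabla p-\Lambda\times u,\qquad Ds=-w,
\end{equation}
and $D\theta=-\frac23\dv u$.

\step4 the mean effect of the waves. Write $y_1\simeq y_2$ if $y_1-y_2$ tends to zero when integrated against any function in $C_c^\infty([0,\infty)\times\overline\Omega)$. If $y$ is a product of two components of $W$ or $\nabla W$, then $Dy\simeq0$, by an integration by parts in time. Let $\omega:=\partial_1u_2-\partial_2u_1$ and $J:=\partial_zu_h-\nabla_hw$. Then
\[
\mathcal F:=\rho^{-1}\sum_{i=1}^3\partial_i(\rho u_iu_h)=(\dv u-w)u_h+\omega u_h^\perp+wJ+\tfrac12\nabla_h|u|^2.
\]
The horizontal part of $\Lambda\times u$ is $(\lambda u_h-w\Lambda_h)^\perp$. Using \eqref{W}, we obtain
\begin{align*}
(\dv u-w)u_h&\simeq n\,Du_h\simeq-n\nabla_hp-n(\lambda u_h-w\Lambda_h)^\perp,\\
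wJ&\simeq s\,DJ\simeq-s\nabla_h\theta-s\bigl((\Lambda\cdot\nabla)u_h-\Lambda_h\dv u\bigr)^\perp.
\end{align*}
There are two cancellations:
\[
n\nabla_hp+s\nabla_h\theta=\nabla_h(\tfrac12n^2+\tfrac34\theta^2),\qquad nw+s\dv u\simeq-D(ns+\tfrac12s^2)\simeq0.
\]
Consequently,
\[
\mathcal F\simeq\nabla_h(\tfrac12|u|^2-\tfrac12n^2-\tfrac34\theta^2)+\bigl((\omega-\lambda n)u_h-\lambda s\,\dL u_h\bigr)^\perp.
\]
The horizontal gradient is orthogonal to $\rho\phi$, and $y^\perp\cdot\phi_h=\lambda^{-1}y\cdot\nabla_h\psi$ for $y\in\R^2$. Introduce the potential vorticity of $W$,
\[
Q:=\lambda^{-1}\omega-n+\dL s-s.
\]
In the next formulas, all integrals include the integration in time. We integrate by parts once to produce $\mathcal F$, and once more in the term containing $\dL u_h$. Since $\dL\psi=\beta$, this gives
\begin{align*}
\int\rho\,u\otimes u:\nabla\phi={}&-\int\rho Q\,u_h\cdot\nabla_h\psi-\int\rho s\,u_h\cdot\nabla_h\beta\\
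&-\int_{z=0}(s\,u_h\cdot\nabla_h\psi+w\,u\cdot\phi)+o(1).
\end{align*}
For the heat flux, we use $\frac52\theta=p+s$ and the following consequences of \eqref{W}:
\[
sw\simeq-\tfrac12D(s^2)\simeq0,\qquad \rho^{-1}\dv(\rho pu)\simeq-\tfrac12D(n^2+|u|^2+\tfrac32\theta^2)\simeq0.
\]
They yield
\[
\int\tfrac52\rho\,\theta\,u\cdot\nabla\beta=\int\rho s\,u_h\cdot\nabla_h\beta-\int_{z=0}wp\beta+o(1).
\]
Adding the two identities, we arrive at
\begin{equation}\label{ertel}
\cN(W)=-\int\rho Q\,u_h\cdot\nabla_h\psi-\int_{z=0}\bigl(s\,u_h\cdot\nabla_h\psi+w(u\cdot\phi+p\beta)\bigr)+o(1).
\end{equation}

\step5 passing to the limit. For $\pi\in C_c^\infty(\overline\Omega)$, let
\[
\ell_\eps(t;\pi):=\int_\Omega\rho\la(\xi\cdot V_\eps)\cG[\pi]\ra=\int_\Omega\rho\bigl(n_V\pi+s_V\,\dL\pi+u_V\cdot u[\pi]\bigr),
\]
where the subscript $V$ marks the components of $V_\eps$. The space $W^{1,1}(0,T)$ is compactly embedded in $L^2(0,T)$. Thus \eqref{W11} and \eqref{strongrelax} give
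\begin{equation}\label{ell}
\ell_\eps(\cdot\,;\pi)\to0\quad\text{in }L^2(0,T).
\end{equation}

First, take $\pi(y)=\rho(y)^{-1}\eta_\delta(y_1-x_1)\eta_\delta(y_2-x_2)\eta_{\delta'}(y_3-z)$, periodized in $y_1,y_2$. Integration by parts shows that
\[
Q(t,x)=-\int\ell_\eps(t+\eps\tau;\pi)\,\eta_\delta(\tau)\,d\tau.
\]
By \eqref{ell} and dominated convergence in $x$, $Q\to0$ in $L^2_\loc$. The first term on the right of \eqref{ertel} therefore tends to zero.

For the terms on the ground, let $\psi$ vanish for $t\ge T$, and put
\[
\vartheta(\delta'):=\sup_\eps\bigl\||U_\eps|+|U|\bigr\|_{L^2((0,T+1)\times\mathbb T^2\times(0,\delta'))}.
\]
By Lemma \ref{lm:ui}, $\vartheta(\delta')\to0$ as $\delta'\to0$. The definition of $W$ gives
\begin{equation}\label{trace1}
\|W|_{z=0}\|_{L^2((0,T)\times\mathbb T^2)}\le C(\delta')^{-1/2}\vartheta(\delta').
\end{equation}
Now take
\[
\pi(y)=-\eta_\delta(y_1-x_1)\eta_\delta(y_2-x_2)\int_{y_3}^\infty e^{z'}\eta_{\delta'}(z')\,dz'.
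\]
This function vanishes for $y_3\ge\delta'$. It is bounded, with its horizontal derivatives, independently of $\delta'$. Moreover, $\rho\,\partial_3\pi$ is exactly the spatial kernel that defines $W(t,x_h,0)$. Hence the average of $\ell_\eps(t+\eps\tau;\pi)$ against $\eta_\delta(\tau)$ equals $s(t,x_h,0)$ plus a remainder. The remainder consists of integrals of $V_\eps$ over $\{y_3<\delta'\}$ against kernels bounded by $C_\delta$, so its $L^2$ norm is at most $C_\delta(\delta')^{1/2}\vartheta(\delta')$.

Similarly, take $\Xi(t',y)=\eps^{-1}\eta_\delta((t'-t)/\eps)\,\pi(y)\,(1,0,0)$ in \eqref{wave}; only the density component is nonzero, so $\Xi$ is admissible. The term containing $\partial_3\pi$ is $w(t,x_h,0)$, since $U$ has no vertical velocity. The other terms on the left of \eqref{wave} obey the same bound as the previous remainder. The right-hand side tends to zero in $L^1_{t,x_h}$. Together with \eqref{ell}, this shows that on the ground
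\begin{equation}\label{trace2}
|s|+|w|\le y_1+y_2,\qquad \|y_1\|_{L^2}\le C_\delta(\delta')^{1/2}\vartheta(\delta'),\qquad \|y_2\|_{L^1}\to0\ \text{ as }\eps\to0.
\end{equation}
Recall that $W$ is bounded when $\delta,\delta'$ are fixed. From \eqref{VW}, \eqref{ertel}, \eqref{trace1} and \eqref{trace2}, we deduce
\[
\limsup_{\eps\to0}|\cN(V_\eps)|\le\varpi(\delta)+C_\delta\,\vartheta(\delta')^2.
\]
Letting $\delta'\to0$ first, and then $\delta\to0$, proves \eqref{goal}.

We return to the notation of Step 1. We have $\cN(U)=\int\fb(p,p,\psi)\,dt$. Also, $\int_\Omega\Sigma:\nabla\phi=\int_\Omega\nabla u:\nabla\phi$, because $u$ and $\phi$ are horizontal and divergence free. By \eqref{goal} and \eqref{constitutive}, the limit of \eqref{slow} is \eqref{weakQG}, with $p^{in}$ given by \eqref{initial}. This equation and the bound in $L^\infty(0,\infty;\cH)$ make $p$ weakly continuous in $\cH$, after a change on a null set of times. Then \eqref{energy} holds for every $t$. The proof of Theorem \ref{thm:weak} is complete. \qed

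\section{Strong convergence for well-prepared initial data}\label{sec:strong}

We now prove Theorem \ref{thm:strong}. Only horizontal derivatives need to be estimated. Uniqueness is obtained by the argument of Serrin \cite{Serrin}, which was adapted to a vanishing density in \cite{LT}.

\step1 existence of regular solutions. Use Galerkin spaces spanned by products of horizontal trigonometric polynomials of bounded degree with finitely many functions in $C_c^\infty([0,\infty))$. By Lemma \ref{lm:hardy}, they can be chosen increasing, with union dense in $\cV$. They are invariant under $\nabla_h$, and the $\cH$-orthogonal projections onto them commute with $\nabla_h$. Testing with the approximate solution $p$ gives
\[
\frac12\frac d{dt}\|p\|_\cH^2+\fa(p,p)=0.
\]
Let $\mathcal E:=\|\nabla_hp\|_\cH^2$ and $\mathcal Z:=\sum_{j=1,2}\fa(\partial_jp,\partial_jp)$. By the Poincar\'e inequality and \eqref{hardy}, $\mathcal E\le\|\nabla_hp\|_\cV^2\le C\mathcal Z$. Testing with $-\Delta_hp$, and using the antisymmetry of $\fb$ and \eqref{trilinear}, we get
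\[
\frac12\frac{d\mathcal E}{dt}+\mathcal Z=-\sum_{j=1,2}\fb(\partial_jp,\partial_jp,p)\le C\mathcal E^{3/4}\mathcal Z^{3/4}.
\]
Thus $d\mathcal E/dt+c\,\mathcal E\le C\mathcal E^3$ for some $c>0$. This bounds $\mathcal E$ for a positive time, and for all times if $\mathcal E(0)$ is small. For each fixed basis element $\pi$, the derivative of $(p,\pi)_\cH$ is bounded in $L^{4/3}(0,T)$, by \eqref{trilinear}. As $\cV$ is compactly embedded in $\cH$, a subsequence converges strongly in $L^2(0,T;\cH)$. Its limit is the solution required in the first part of the theorem.

\step2 weak-strong uniqueness. Let $p$ be any solution as in the first part, let $T<T^*$, and put $y:=\rho^{1/2}X[p]$. Ladyzhenskaya's inequality on each horizontal layer and the one-dimensional Sobolev inequality in $z$ give
\[
\|y\|_{L^4(\Omega)}^4\le C\|y\|_{L^2}\|\partial_zy\|_{L^2}\bigl(\|y\|_{L^2}^2+\|\nabla_hy\|_{L^2}^2\bigr).
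\]
The right-hand side is integrable on $(0,T)$. Since $|\fb(p,p,\pi)|\le C\|y\|_{L^4}^2\|\pi\|_\cV$, Lemma \ref{lm:hardy} shows that $\partial_tp\in L^2(0,T;\cV')$. Hence $p\in C([0,T];\cH)$, and
\begin{equation}\label{equality}
\frac12\|p(t)\|_\cH^2+\int_0^t\fa(p,p)=\frac12\|p^{in}\|_\cH^2.
\end{equation}

Let $\tilde p$ be a limit point given by Theorem \ref{thm:weak}. For the data under consideration, it has the initial value $p^{in}$, and it satisfies \eqref{equality} with $\le$ in place of $=$. By Lemma \ref{lm:hardy}, its equation can be tested with any function in $C^1([0,T];\cV)$. We test it with time mollifications of $p$, after reflecting $p$ about $t=0$ and $t=T$. These converge in $C([0,T];\cH)\cap L^2(0,T;\cV)$. Their time derivatives converge in $L^2(0,T;\cV')$, and their horizontal gradients in $L^4(0,T;\cH)$. By \eqref{trilinear} we can pass to the limit. Using also the equation for $p$, we find
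\[
(\tilde p(t),p(t))_\cH+2\int_0^t\fa(\tilde p,p)=\|p^{in}\|_\cH^2+\int_0^t\bigl(\fb(\tilde p,\tilde p,p)+\fb(p,p,\tilde p)\bigr).
\]
With $P:=\tilde p-p$, the last integrand equals $\fb(P,P,p)$. Subtracting this identity from the sum of the two energy relations gives
\[
\frac12\|P(t)\|_\cH^2+\int_0^t\fa(P,P)\le C\int_0^t\|\nabla_hp\|_\cH\|P\|_\cH^{1/2}\|P\|_\cV^{3/2}.
\]
Young's and Gr\"onwall's inequalities imply $P=0$ on $[0,T]$. Thus the whole family converges weakly to the same limit on this interval.

\step3 strong convergence. Integrate \eqref{bounds} over $t\in(0,T)$. By \eqref{diss}, Fatou's lemma and \eqref{equality},
\begin{align*}
\limsup_{\eps\to0}\frac12\int_0^T\!\!\int_\Omega\rho\la k_\eps^2\ra&\le\int_0^T\Bigl(\frac12\|p^{in}\|_\cH^2-\int_0^t\fa(p,p)\Bigr)d t\\
&=\frac12\int_0^T\!\!\int_\Omega\rho\la\cG[p]^2\ra.
\end{align*}
Since $k_\eps\rightharpoonup\cG[p]$, the convergence is strong in $L^2(0,T;L^2(\rho M))$. The convergence of the entropy follows from $\eps^{-2}H(F_\eps)=\frac12\int_\Omega\rho\la k_\eps^2\ra$, and that of the fluctuation follows from \eqref{kappr}. This proves Theorem \ref{thm:strong}. \qed

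\end{document}
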